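\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
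\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\leb}{leb}
\title{The singularity conjecture fails in rank at least four\\ and holds for real hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a semisimple Lie group of real rank at least four, for instance $\SL_d(\Z)$ with $d\geq5$. We construct a finitely supported symmetric generating measure on $\Gamma$ whose stationary measure on the flag variety has a square-integrable density. This disproves the singularity conjecture for discrete groups. We also prove the conjecture for all discrete groups of isometries of real hyperbolic space, in every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple linear real Lie group without compact factors. Write $B$ for its full flag variety, and $\leb$ for the probability measure on $B$ invariant under a fixed maximal compact subgroup. A probability measure $\mu$ on a subgroup $\Gamma<G$ is \emph{generating} if its support generates $\Gamma$ as a group. When $\Gamma$ is Zariski-dense, exactly one probability measure $\nu$ on $B$ satisfies $\mu*\nu=\nu$, see \cite[Proposition~10.1]{BQbook}. This is the Furstenberg measure of $\mu$. Its absolutely continuous part is again stationary, so either $\nu\ll\leb$ or $\nu\perp\leb$.

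Furstenberg \cite{Fur} showed that lattices carry infinitely supported measures with $\nu\ll\leb$. Kaimanovich and Le Prince \cite{KLP} conjectured that a finitely supported measure on $\SL_d(\R)$ never has this property. Counterexamples generating dense subgroups were found by B\'ar\'any--Pollicott--Simon \cite{BPS}, Bourgain \cite{Bou} and Benoist--Quint \cite{BQ}. The conjecture has since been understood in the following form, see \cite{Ben} and \cite[Conjecture~1.1]{KZ}.

\begin{conjecture}[Singularity conjecture]
If $\mu$ is a finitely supported generating measure on a Zariski-dense discrete subgroup of $G$, then $\nu\perp\leb$.
\end{conjecture}

For subgroups of \emph{infinite covolume}, it was proved by Kim--Zimmer \cite{KZ} when $G$ has rank one or property (T); see also Lee--Tiozzo--Van Limbeek \cite{LTV}. For \emph{non-uniform real hyperbolic lattices}, we refer to Guivarc'h--Le Jan \cite{GLJ}, Gekhtman--Tiozzo \cite{GT} and Randecker--Tiozzo \cite{RT}.

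The first general results on \emph{uniform lattices} are recent. B\'enard \cite{Ben} settled the conjecture for $G=\PSL_2(\R)$. Kosenko--Tiozzo \cite{KT} did so independently for measures whose support generates $\Gamma$ as a semigroup. Under that same assumption, Bogachev \cite{Bog} treated the uniform lattices of $\Isom(\HH^n)$ that contain a convex cocompact subgroup of codimension one. Such a subgroup always exists for $n\leq3$, but its existence is open in general. To our knowledge, the conjecture had not been decided for any irreducible lattice of higher rank.

\medskip
Our main result is that the conjecture is false.

\begin{theorem}\label{thm:main}
Assume that $G$ has real rank at least $4$, and let $\Gamma<G$ be an irreducible lattice. There is a finitely supported symmetric generating measure $\mu$ on $\Gamma$ whose Furstenberg measure is equivalent to $\leb$, with density in $L^2(B)$. The same conclusion holds for every probability measure with the same support that is close enough to $\mu$.
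\end{theorem}

This applies to every lattice of $\PSL_d(\R)$ for $d\geq5$, uniform or not. Irreducibility cannot be dropped: for a product of Fuchsian lattices, the marginals of $\nu$ are singular by \cite{Ben}.

Our second result extends B\'enard's theorem, which is the case $n=2$, to every dimension. It removes from Bogachev's theorem both the codimension-one subgroup and the semigroup assumption.

\begin{theorem}\label{thm:hyp}
Let $n\geq2$, and let $\mu$ be a finitely supported generating measure on a non-elementary discrete subgroup of $\Isom(\HH^n)$. Then its stationary measure on $\partial\HH^n$ is singular with respect to $\leb$.
\end{theorem}

We do not settle the case of irreducible lattices of rank two or three, nor that of lattices in the other groups of rank one.

\medskip
The \emph{mechanism} behind Theorem~\ref{thm:main} is best seen through an analogy. Let $r$ be the rank. The density of $\mu^{*n}*\leb$ at a flag $\xi$ is a weighted sum over paths, and the paths that matter stay near the Weyl chamber pointing to $\xi$. They drift in one direction and diffuse in the $r-1$ others. Their weights depend on how the lattice points happen to fall near the chamber. This resembles a directed polymer in a random environment. For independent weights, Imbrie--Spencer \cite{IS} and Bolthausen \cite{Bol} showed that the normalized partition function stays bounded in $L^2$ if the disorder is weak and there are at least three transverse dimensions. We use no result on polymers, but this explains the threshold $r-1\geq3$.

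\medskip
\noindent{\bf Detailed summary of the proofs.}
We take a bi-$K$-invariant density $m$ on $G$, spread over a region of size $R$ in the Weyl chamber, and let $\mu$ be its normalized restriction to $\Gamma$. The measure $\leb$ is $m$-stationary, and the task is to control the errors caused by $\mu-m$. We measure the truncated Green function $\cG_n=\sum_{j\leq n}\mu^{*j}$ in a weighted $\ell^2$-norm $\norm\cdot_\rho$.

Each simple root gives a notion of frequency for functions on $B$. In Section~\ref{sec:transport} we describe how a discrete group transports these frequencies. In Section~\ref{sec:onestep} we show that $\mu-m$ produces almost no low frequencies. This follows from the spectral gap of $L^2(\Gamma\backslash G)$, by a duality argument in the spirit of Gorodnik--Nevo \cite{GN}. The interplay of frequency and spectral gap goes back to \cite{Bou,BQ}.

In Section~\ref{sec:orth} we deduce that errors made at distant points of the Weyl chamber are almost orthogonal. Their sum therefore has $L^2$-norm $O(R^{r/4}\norm{\cG_n}_\rho)$. In Section~\ref{sec:boot} we bound $\cG_{n+1}$ in terms of these errors. The bound involves an integral which plays the role of the expected number of meetings of two independent walks in $\R^r$. For $r\geq4$ it is finite and small. We obtain $\norm{\cG_{n+1}}_\rho\leq1+O(R^{-r/4})\norm{\cG_n}_\rho$, and conclude by induction.

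Section~\ref{sec:hyp} proves Theorem~\ref{thm:hyp} and can be read on its own. The idea of factoring the current of the walk through a thickened wall is due to Kosenko--Tiozzo \cite{KT}. The use of a dimension count across the wall is due to Bogachev \cite{Bog}. Both need the wall to have a cocompact stabilizer in $\Gamma$. We average instead over all hyperplanes, and replace the stabilizer by the mass transport principle \cite{BLPS}.

\paragraph{Conventions and notations.}
Between numbers, $x\ll y$ means $|x|\leq Cy$. The constants $c,C>0$ may change from line to line. They depend only on $G$, $\Gamma$ and some fixed bump functions, unless a subscript indicates otherwise. In particular they never depend on $R$ or $n$. We write $x^+=\max(x,0)$ and $\langle b\rangle=1+|b|$. An unmarked norm is an $L^2$-norm or an operator norm.

\section{Transport of frequencies on the flag variety}\label{sec:transport}

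In this section, $\Gamma$ is any discrete subgroup of $G$.

\subsection{The Iwasawa cocycle}

Fix an Iwasawa decomposition $G=KAN$, with Cartan involution $\theta$. Let $M$ be the centralizer of $A$ in $K$, so that $B=G/MAN=K/M$, with base point $\eta_0$. Let $\fa$ be the Lie algebra of $A$, with the Killing norm, and $r=\dim\fa$. Let $\fa^+$ be the closed Weyl chamber, $\rho$ the half-sum of the positive roots with multiplicities, and $\kappa:G\to\fa^+$ the Cartan projection. Write $g\in Ke^{H(g)}n(g)$ with $H(g)\in\fa$ and $n(g)\in N$, and set
\[
\sigma(g,kM)=H(gk),\qquad \tau(g,\eta)=|\kappa(g)-\sigma(g,\eta)|.
\]
We freely use the following standard facts. The map $\sigma$ is a cocycle, and $|\sigma(g,\eta)|\leq|\kappa(g)|$. Multiplying $g$ by $h$ on either side moves $\kappa(g)$ by at most $|\kappa(h)|$. The Jacobian of $g$ at $\eta$ is $e^{-2\rho\sigma(g,\eta)}$. Haar measure is $e^{2\rho(a)}\dd k\dd a\dd n$ in the coordinates $ke^an$, and $\{|\kappa-b|\leq1\}$ has measure comparable to $e^{2\rho(b)}$ for $b\in\fa^+$.

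For $t\in\fa^*$, define a representation of $G$ on $L^2(B)$ by
\[
(\pi_t(g)\varphi)(g\eta)=e^{(2\rho+it)\sigma(g,\eta)}\varphi(\eta).
\]
Thus $\pi=\pi_0$ is the push-forward of densities. If $m$ is a compactly supported bi-$K$-invariant measure, then
\begin{equation}\label{eq:rankone}
\pi_t(m)\varphi=\widehat m(t)\int_B\varphi,\qquad\text{where }\ \widehat m(t)=\int e^{itH(g)}\dd m(g).
\end{equation}
The Fourier transform on $\fa$ is $\widehat f(t)=\int f(a)e^{it(a)}\dd a$.

\begin{lemma}\label{lem:tail}
For $g\in G$, $k\in K$ and $v\geq0$, we have
\[
\leb\{\tau(g,\cdot)\geq v\}\ll e^{-cv},\qquad \norm{\Ad n(gk)^{\pm1}}\ll e^{C\tau(g,kM)}.
\]
\end{lemma}

\begin{proof}
For each simple root $\alpha$, there is a Euclidean representation of $G$ with highest weight $\lambda_\alpha$ and unit highest weight vector $v_\alpha$, with the following properties \cite[\S6.8]{BQbook}. The $\lambda_\alpha$ form a basis of $\fa^*$, the transpose of $g$ is $\theta(g)^{-1}$, and
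\[
\norm g=e^{\lambda_\alpha\kappa(g)},\qquad\norm{gkv_\alpha}=e^{\lambda_\alpha\sigma(g,kM)}.
\]
So $\tau(g,kM)$ is comparable to $\max_\alpha\log(\norm g/\norm{gkv_\alpha})$.

If $g=k_1e^{\kappa(g)}k_2$, then $\norm{gkv_\alpha}\geq\norm g\,|\langle k_2kv_\alpha,v_\alpha\rangle|$. The function $k\mapsto\langle kv_\alpha,v_\alpha\rangle$ is real-analytic and nonzero on the compact connected group $K$. It is therefore smaller than $e^{-v}$ in absolute value only on a set of measure $\ll e^{-cv}$. This gives the first claim.

Write $gk=k'e^\sigma n$. Then $n^{\mathsf T}v_\alpha=e^{-\lambda_\alpha(\sigma)}(gk)^{\mathsf T}k'v_\alpha$ has norm at most $e^{C\tau}$. The tuple $(v_\alpha)_\alpha$ has trivial stabilizer in the unipotent group $\theta N$, and orbits of unipotent groups on affine varieties are closed \cite{Ros}. So the orbit map is a closed embedding, and $\Ad n^{\pm1}$ is a polynomial function of $(n^{\mathsf T}v_\alpha)_\alpha$. This gives the second claim.
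\end{proof}

\begin{lemma}\label{lem:count}
Let $\xi\in B$, and write $\sigma_g=\sigma(g,g^{-1}\xi)$. For $a\in\fa$ and $v\geq0$,
\[
\sum_{\gamma\in\Gamma:\ |\sigma_\gamma-a|\leq1,\ |\sigma_\gamma-\kappa(\gamma)|\geq v}e^{2\rho(\sigma_\gamma-\kappa(\gamma))}\ll e^{-cv}.
\]
Moreover, the image under $H$ of the measure $e^{-2\rho\kappa(g)}\dd g$ has a bounded density.
\end{lemma}

\begin{proof}
Since $\sigma_g=-\sigma(g^{-1},\xi)$, both $\sigma_g$ and $\kappa(g)$ move by $O(1)$ when $g$ is multiplied on the right by a bounded element. As $\Gamma$ is discrete, the sum is bounded by a multiple of the corresponding integral over $G$, with the conditions relaxed by a constant. That integral does not depend on $\xi$. Averaging over $\xi$ and substituting $\xi=g\eta$ turns it into
\[
\int_Ge^{-2\rho\kappa(g)}\leb\{|\sigma(g,\cdot)-a|\leq C,\ \tau(g,\cdot)\geq v-C\}\dd g\ll\int_{\fa^+}e^{-c\max(|b-a|,v)}\dd b,
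\]
by Lemma~\ref{lem:tail}. The first claim follows.

For $v=0$, the same bound shows that the image measure gives bounded mass to unit balls. Its density $e^{2\rho(a)}\int_Ne^{-2\rho\kappa(e^an)}\dd n$ changes by a bounded factor when $a$ moves by one unit, so it is bounded.
\end{proof}

For a finitely supported function $\omega$ on $\Gamma$, set
\[
\norm\omega_\rho^2=\sum_\gamma|\omega(\gamma)|^2e^{2\rho\kappa(\gamma)}.
\]

\begin{lemma}\label{lem:CS}
Let $a\in\fa$ and $v\geq0$. Suppose that each $\varphi_\gamma\in L^2(B)$ vanishes outside $\{|\sigma(\gamma,\cdot)-a|\leq1,\ \tau(\gamma,\cdot)\geq v\}$. Then
\[
\Bigl\|\sum_\gamma\omega(\gamma)\pi(\gamma)\varphi_\gamma\Bigr\|^2\ll e^{-cv}\sum_\gamma|\omega(\gamma)|^2e^{2\rho\kappa(\gamma)}\norm{\varphi_\gamma}^2.
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and Lemma~\ref{lem:count}, the squared modulus of the sum is pointwise $\ll e^{-cv}\sum_\gamma|\omega(\gamma)|^2e^{2\rho\kappa(\gamma)}\pi(\gamma)(|\varphi_\gamma|^2)$. Integrate over $B$.
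\end{proof}

\subsection{Frequencies along a simple root}

Fix a simple root $\alpha$ and an orthonormal basis $(X_i)$ of its root space. The vectors $Z_i=X_i+\theta X_i$ act on functions on $K$ by differentiation on the right. For a function $\psi$ on $B$, seen as an $M$-invariant function on $K$, set $\nabla\psi=(Z_i\psi)_i$. The norm $|\nabla\psi|$ is a function on $B$.

The self-adjoint operator $D=(1-\sum_iZ_i^2)^{1/2}$ on $L^2(B)$ satisfies $\norm{D\psi}^2=\norm\psi^2+\norm{\nabla\psi}^2$. For $x\in\R$, let $S_x$ be its spectral projection onto $[0,e^x]$. Then
\[
\norm{DS_x\psi}\leq e^x\norm\psi,\qquad\norm{(1-S_x)\psi}\leq e^{-x}\norm{D\psi},\qquad S_x=0\ \text{ for }x<0.
\]
These projections commute with $K$, so smooth functions are dense in their ranges. The objects $\nabla,D,S_x$ depend on $\alpha$, and all statements about them hold for every simple root.

\begin{lemma}\label{lem:grad}
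For $g\in G$, $\eta\in B$ and smooth $\psi$,
\[
|\nabla(\psi\circ g)|(\eta)=e^{-\alpha\sigma(g,\eta)}|\nabla\psi|(g\eta),\qquad|\nabla\sigma(g,\cdot)|(\eta)\ll e^{C\tau(g,\eta)}.
\]
\end{lemma}

\begin{proof}
Let $\eta=kM$ and $gk=k'e^\sigma n$. Then $gk\exp(zZ_i)=k'\exp(z\Ad(e^\sigma n)Z_i)e^\sigma n$. Since $\alpha$ is simple, $\Ad(e^\sigma n)Z_i$ equals $e^{-\alpha(\sigma)}Z_i$ plus an element of the Lie algebra of $MAN$. This proves the first formula. The derivative $Z_i\sigma$ is the $\fa$-component of that element. It is $\ll\norm{\Ad n}$, and Lemma~\ref{lem:tail} applies.
\end{proof}

\subsection{The transport estimates}

Fix a smooth radial probability density $\zeta$ on $\fa$ which is positive exactly on the open unit ball. Note that $\widehat\zeta(t)\gg1$ for $|t|\leq1$. We split $\pi(\omega)\varphi$ according to the value of the cocycle, by setting
\[
\cT_\omega\varphi(a)=\sum_\gamma\omega(\gamma)\,\pi(\gamma)\bigl[\zeta(a-\sigma(\gamma,\cdot))\,\varphi\bigr]\qquad(a\in\fa).
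\]
This is an element of $\cL=L^2(\fa,L^2(B))$, and
\begin{equation}\label{eq:mellin}
\int\cT_\omega\varphi(a)e^{it(a)}\dd a=\widehat\zeta(t)\,\pi_t(\omega)\varphi.
\end{equation}
For $\cA\in\cL$, we write $S_{x(a)}\cA$ for the function $a\mapsto S_{x(a)}\cA(a)$. The next proposition says that $\cT_\omega\varphi(a)$ has roughly the frequencies of $\varphi$, multiplied by $e^{\alpha(a)}$.

\begin{proposition}\label{prop:transport}
There is $s>0$ such that the following holds, where
\[
\cN_y(\varphi)=\sum_{j\geq0}e^{-2sj}\norm{S_{y+j}\varphi}.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\norm{\cT_\omega\varphi}_\cL\ll\norm\omega_\rho\norm\varphi$.
\item $\norm{(1-S_{\alpha(a)+u})\cT_\omega1}_\cL\ll e^{-cu}\norm\omega_\rho$ for $u\geq0$.
\item Let $y\in\R$, and let $x:\fa\to\R$ be an affine function with $x(a)\leq y+\max(\alpha(a),\alpha\kappa(\gamma))$ for all $a\in\fa$ and $\gamma\in\supp\omega$. Then $\norm{S_{x(a)}\cT_\omega\varphi}_\cL\ll\norm\omega_\rho\,\cN_{y^+}(\varphi)$.
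\end{enumerate}
\end{proposition}

\begin{proof}
Item (i) is Lemma~\ref{lem:CS} integrated over $a$. The same bound holds for
\[
\cT^\sharp\varphi(a)=\sum_\gamma|\omega(\gamma)|\,\pi(\gamma)\bigl[\one_{|\sigma(\gamma,\cdot)-a|\leq1}\,\varphi\bigr].
\]

Let $v\geq1$. Let $h_{\gamma,a}$ be the product of $\zeta(a-\sigma(\gamma,\cdot))$ with a smooth cutoff in $\tau(\gamma,\cdot)-v$, equal to $1$ on $\{\tau\leq v\}$ and to $0$ on $\{\tau\geq v+1\}$. Put $\cT'\varphi(a)=\sum_\gamma\omega(\gamma)\pi(\gamma)[h_{\gamma,a}\varphi]$. By Lemma~\ref{lem:CS},
\begin{equation}\label{eq:bad}
\norm{\cT_\omega\varphi-\cT'\varphi}_\cL\ll e^{-cv}\norm\omega_\rho\norm\varphi.
\end{equation}
On the support of $h_{\gamma,a}$, we have $|\nabla h_{\gamma,a}|+|\nabla\sigma|\ll e^{Cv}$. On the same set, the numbers $\alpha(a)$, $\alpha(\sigma)$ and $\alpha\kappa(\gamma)\geq0$ differ by $O(v)$.

(ii) Lemma~\ref{lem:grad} gives $|\cT'1(a)|+|\nabla\cT'1(a)|\ll e^{\alpha(a)+Cv}\,\cT^\sharp1(a)$. Hence $\norm{(1-S_{\alpha(a)+u})\cT'1}_\cL\ll e^{Cv-u}\norm\omega_\rho$. Take $v=1+u/2C$ and add \eqref{eq:bad}.

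(iii) Suppose first that $S_{y^++u}\varphi=0$ for some $u\geq0$. Put $\varphi'=D^{-2}\varphi$ and $\varphi''=|\varphi'|+|\nabla\varphi'|$, so that $\norm{\varphi''}\ll e^{-y^+-u}\norm\varphi$. Let $\psi_a$ be a smooth function in the range of $S_{x(a)}$. Integration by parts and Lemma~\ref{lem:grad} give
\begin{align*}
\Bigl|\int_B\varphi\,h_{\gamma,a}\,(\psi_a\circ\gamma)\Bigr|
&\leq\int_B\varphi''\bigl(|h_{\gamma,a}\,\psi_a\circ\gamma|+|\nabla(h_{\gamma,a}\,\psi_a\circ\gamma)|\bigr)\\
&\ll e^{Cv}\int_{|\sigma(\gamma,\cdot)-a|\leq1}\varphi''\cdot\bigl(|\psi_a|+e^{y-x(a)}|\nabla\psi_a|\bigr)\circ\gamma.
\end{align*}
Summing over $\gamma$, we get $\norm{S_{x(a)}\cT'\varphi(a)}\ll e^{Cv+y^+}\norm{\cT^\sharp\varphi''(a)}$. With \eqref{eq:bad} and $v=1+u/2C$, this yields
\[
\norm{S_{x(a)}\cT_\omega\varphi}_\cL\ll e^{-2su}\norm\omega_\rho\norm\varphi
\]
for some $s>0$. In general, write $\varphi=S_{y^+}\varphi+\sum_{j\geq0}(S_{y^++j+1}-S_{y^++j})\varphi$. Apply (i) to the first term and the last estimate to the others.
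\end{proof}

\section{Lattice points versus Haar measure}\label{sec:onestep}

From now on, and until the end of Section~\ref{sec:boot}, $\Gamma$ is an irreducible lattice. We normalize Haar measure so that $Y=\Gamma\backslash G$ has volume one. In this section we define $\mu$ and compare it with its continuous model.

\subsection{Horocycle averages}

Let $U$ be the representation of $G$ by right translations on the space $L^2_0(Y)$ of functions of mean zero. Irreducibility is used only through the \emph{strong spectral gap}: some tensor power of $U$ is tempered. See the introduction of \cite{KS} for this theorem, and \cite{CHH} for its formulation by tensor powers.

Choose $X^+$ in the root space of $\alpha$ so that $X^+$, $X^-=-\theta X^+$ and $X^0=[X^+,X^-]$ form an $\mathfrak{sl}_2$-triple. Put $u_z=\exp(zX^+)$ and $Z=X^+-X^-$. Temperedness passes to closed subgroups. By \cite{CHH}, the coefficients of $U$ between unit eigenvectors of $Z$ are therefore bounded on this copy of $\SL_2(\R)$ by a fixed positive power of the Harish-Chandra function. Expanding a smooth vector $f$ in eigenvectors of $Z$, we get
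\begin{equation}\label{eq:mixing}
|\langle U(u_z)f,f\rangle|\ll\langle z\rangle^{-c}(\norm f+\norm{Zf})^2.
\end{equation}

\begin{lemma}\label{lem:horo}
For $L,T\geq1$, there is a probability measure $\varpi$ on $[-2LT,2LT]$ such that every smooth vector $f\in L^2_0(Y)$ satisfies
\[
\Bigl\|\int U(u_z)f\dd\varpi(z)\Bigr\|\ll T^{-c}\bigl(\norm f+\norm{X^0f}+L^{-1}\norm{X^-f}\bigr).
\]
\end{lemma}

\begin{proof}
Translating $f$ by an element of $\exp(\R X^0)$ reduces us to $L=1$. Let $f'$ be the average of $U(u_z)f$ against a fixed smooth probability density on $[-1,1]$. We have $\Ad(u_{-z})X^-=X^--zX^0-z^2X^+$, and derivatives along $X^+$ can be integrated by parts. Hence $\norm{f'}+\norm{Zf'}\ll\norm f+\norm{X^0f}+\norm{X^-f}$. Now average $U(u_z)f'$ over $z\in[0,T]$, expand the squared norm, and use \eqref{eq:mixing}.
\end{proof}

\subsection{Equidistribution in one shell}

Fix a smooth, compactly supported, symmetric, bi-$K$-invariant probability density $\beta$ on $G$, positive at the identity. For $b\in\fa^+$, let $p_b$ be the probability density on $G$ proportional to $\zeta(\kappa(g)-b)$, and set
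\[
m_b=\beta*p_b*\beta.
\]
Then $m_b\ll e^{-2\rho(b)}$, and $m_b$ is supported in $\{|\kappa-b|\leq C\}$. For a continuous density $m$ on $G$, write $m^\Gamma=\sum_\gamma m(\gamma)\delta_\gamma$.

\begin{proposition}\label{prop:shell}
For $b\in\fa^+$, $|t|\leq1$ and $0\leq x\leq\alpha(b)$, we have
\[
\norm{S_x\,\pi_t(m_b^\Gamma-m_b)}\ll e^{-c(\alpha(b)-x)}.
\]
\end{proposition}

\begin{proof}
Let $\varphi,\psi$ be smooth unit vectors in $L^2(B)$ with $S_x\psi=\psi$. Define functions on $G$ by
\[
\varphi^\flat(y)=\beta(y)e^{-(2\rho+it)H(y)}\varphi(y\eta_0),\qquad\psi^\flat(y)=\beta(y)e^{itH(y)}\psi(y\eta_0).
\]
Let $\widetilde\varphi,\widetilde\psi$ be their sums over $\Gamma$, which are functions on $Y$. Put $f=\widetilde\psi-\int_Y\widetilde\psi$. The function $y\mapsto\psi(y\eta_0)$ is right $N$-invariant, so its derivative along $X^-$ equals its derivative along $-Z$. Lemma~\ref{lem:grad} then gives
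\[
\norm{\widetilde\varphi}+\norm f+\norm{X^0f}+e^{-x}\norm{X^-f}\ll1.
\]

We first move the problem to $Y$. Equip $AN$ with the measure $\dd h=e^{2\rho(a)}\dd a\dd n$, where $h=e^an$. For $g\in G$,
\[
m_b(g)=\int_G\beta(y)\int_{AN}\beta(gyh^{-1})p_b(h)\dd h\dd y,
\]
and the integrand in $y$ is right $K$-invariant. For any right $K$-invariant $f_1$ on $G$ and any $f_2$ on $B$, we have $\int_Gf_1\int_Bf_2=\int_Gf_1(y)e^{-2\rho H(y)}f_2(y\eta_0)\dd y$. Apply this with $f_2=\varphi\,e^{it\sigma(g,\cdot)}\,\psi\circ g$. Since $\sigma(g,y\eta_0)=H(gyh^{-1})+H(h)-H(y)$, we obtain
\[
m_b(g)\int_B(\pi_t(g)\varphi)\,\psi=\int_{AN}p_b(h)e^{itH(h)}\int_G\varphi^\flat(y)\psi^\flat(gyh^{-1})\dd y\dd h.
\]
Sum over $g\in\Gamma$ and subtract the integral over $g\in G$. This gives
\[
\int_B\bigl(\pi_t(m_b^\Gamma-m_b)\varphi\bigr)\psi=\int_Y\widetilde\varphi\cdot\cM f,\qquad\text{where }\ \cM=\int_{AN}p_b(h)e^{itH(h)}U(h^{-1})\dd h.
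\]

We next show that $\cM$ is almost invariant under long horocycles. Left translation by $u_z$ preserves $\dd h$ and $H$, so
\[
\norm{\cM U(u_z)-\cM}\leq\int|p_b(u_zh)-p_b(h)|\dd h=2\int\bigl(p_b(h)-p_b(u_zh)\bigr)^+\dd h.
\]
By Lemma~\ref{lem:tail}, the set where $\tau(h,\eta_0)>v$ has $p_b$-mass $\ll e^{-cv}$. On the rest of $\supp p_b$, write $u_zh=h\exp(z\Ad(h^{-1})X^+)$. The same lemma gives $\norm{\Ad(h^{-1})X^+}\ll e^{-\alpha(b)+Cv}$, whence
\[
|p_b(u_zh)-p_b(h)|\ll|z|\,e^{-\alpha(b)+Cv}e^{-2\rho(b)}.
\]
The support of $p_b$ has measure $\ll e^{2\rho(b)}$. Optimizing in $v$, we get $\norm{\cM U(u_z)-\cM}\ll(|z|e^{-\alpha(b)})^c$.

Finally, take $\varpi$ from Lemma~\ref{lem:horo} with $L=e^x$ and $T=e^{(\alpha(b)-x)/2}$. On its support, $|z|e^{-\alpha(b)}\leq2/T$. Since $\norm\cM\leq1$, we conclude that
\[
\norm{\cM f}\ll T^{-c}+\Bigl\|\int U(u_z)f\dd\varpi(z)\Bigr\|\ll T^{-c}.\qedhere
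\]
\end{proof}

\subsection{The measure \texorpdfstring{$\mu$}{mu}}

Choose a point $b_0$ in the open chamber which is fixed by the opposition involution. Let $w$ be a smooth probability density on $\fa$, radial about $b_0$, positive at $b_0$, and compactly supported in the open chamber. For a large parameter $R$, set
\[
m=\int w(b)\,m_{Rb}\dd b,\qquad\mu=\frac{m^\Gamma}{m^\Gamma(\Gamma)}.
\]
The density $m$ is symmetric and bi-$K$-invariant. There is $\delta>0$ such that
\begin{equation}\label{eq:m}
m\ll R^{-r}e^{-2\rho\kappa},\qquad\text{and on }\supp m:\quad|\kappa|\leq CR,\quad\alpha\kappa\geq\delta R.
\end{equation}
Proposition~\ref{prop:shell} with $t=0$ and $x=0$ gives $m_{Rb}^\Gamma(\Gamma)=1+O(e^{-cR})$ for $b\in\supp w$. Hence
\begin{equation}\label{eq:mu}
\mu(\gamma)=\bigl(1+O(e^{-cR})\bigr)\,m(\gamma)\qquad(\gamma\in\Gamma).
\end{equation}

The measure $\mu$ is symmetric and finitely supported. To see that it is generating, pick $\gamma\in\Gamma$ with $m_{Rb_0}(\gamma)>0$. If $\gamma'$ belongs to a fixed finite generating set of $\Gamma$ and $R$ is large, then both $\gamma$ and $\gamma'\gamma$ lie in $\supp\mu$.

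Below we only use that $\mu$ is a probability measure on $\Gamma$ satisfying \eqref{eq:mu}. The last assertion of Theorem~\ref{thm:main} will therefore need no separate proof.

Set $T_t=\pi_t(\mu)$ and $V_t=\pi_t(\mu-m)$. By \eqref{eq:m} and discreteness, $\norm\mu_\rho\ll R^{-r/2}$. Also, $\cT_\mu\varphi(a)$ vanishes for $|a|>CR$. Apply Cauchy--Schwarz in \eqref{eq:mellin}, and use Proposition~\ref{prop:transport}(i) and (iii), the latter with $x$ constant and $y=x-\delta R$. Together with \eqref{eq:rankone}, this gives a constant $C_1\geq1$ such that
\begin{equation}\label{eq:V}
\norm{\pi(\mu+m)}\leq C_1,\qquad\norm{S_xV_t\varphi}\ll\cN_{(x-\delta R)^+}(\varphi)\qquad(x\geq0,\ |t|\leq1).
\end{equation}

\begin{proposition}\label{prop:weak}
For $R$ large, there is $\eps=e^{-cR}$ such that $\norm{S_xV_t^j1}\leq\eps^je^{sx}$ for all $j\geq0$, $x\geq0$ and $|t|\leq1$.
\end{proposition}

\begin{proof}
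Suppose that $\norm{S_x\varphi}\leq e^{sx}$ for all $x\geq0$. It suffices to show that $\norm{S_xV_t\varphi}\ll e^{sx-cR}$. For $x\geq\delta R/2$, this follows from \eqref{eq:V}, because $\cN_y(\varphi)\ll e^{sy}$.

For $x<\delta R/2$, Proposition~\ref{prop:shell} and \eqref{eq:mu} give $\norm{S_xV_t}\ll e^{-c_1R}$ for some $c_1>0$. Put $y=c_1R/2s$. Then $\norm{S_xV_tS_y\varphi}\ll e^{-c_1R/2}$, while \eqref{eq:V} gives
\[
\norm{S_xV_t(1-S_y)\varphi}\ll\sum_{j>y}e^{-2sj}e^{sj}\ll e^{-c_1R/2}.\qedhere
\]
\end{proof}

\section{Almost orthogonality of the errors}\label{sec:orth}

Proposition~\ref{prop:weak} controls $V_t^j1$ only in a weak norm. The goal of this section is the following bound in $L^2(B)$. Recall that $\cG_n=\sum_{j=0}^n\mu^{*j}$, and note that $\norm{\cG_n}_\rho\geq1$.

\begin{proposition}\label{prop:key}
Let $R$ be large. For $n\geq0$, $|t|\leq1/2$ and complex numbers $z_0,\dots,z_n$ of modulus at most one,
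\[
\Bigl\|\sum_{j=0}^nz_jV_t^j1\Bigr\|\ll R^{r/4}\norm{\cG_n}_\rho.
\]
\end{proposition}

\subsection{Decomposition over the Weyl chamber}

Put $z_j=0$ for $j>n$, and
\[
f_p(t)=\widehat m(t)\int_BV_t^p1,\qquad\omega_p=\sum_{i\geq0}z_{i+p}\,\mu^{*i}.
\]
Then $|\omega_p|\leq\cG_n$. Moreover $|f_p(t)|\leq\eps^p$ for $|t|\leq1$, by Proposition~\ref{prop:weak}. Telescoping gives $V_t^i=T_t^i-\sum_{j<i}T_t^j\pi_t(m)V_t^{i-1-j}$. With \eqref{eq:rankone}, we deduce that for every $\ell\geq0$,
\begin{equation}\label{eq:push}
\sum_jz_jV_t^j1=\sum_{j<\ell}z_jV_t^j1+\pi_t(\omega_\ell)V_t^\ell1-\sum_{p\geq\ell}f_p(t)\,\pi_t(\omega_{p+1})1.
\end{equation}

We now take Fourier transforms in $t$. Fix a smooth function $\chi$ on $\fa^*$, supported in the unit ball and equal to $1$ for $|t|\leq1/2$. Define Schwartz functions $\Phi_j:\fa\to L^2(B)$ and $\Theta_p:\fa\to\mathbb C$ by
\[
\widehat\Phi_j(t)=\chi(t)V_t^j1,\qquad\widehat\Theta_p(t)=\chi(t)f_p(t).
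\]
We regard $\Theta_p(b)$ as a constant function on $B$. Set $\cA=\sum_jz_j\,\zeta*\Phi_j$, and write $\omega\star\Phi(a)=\int\cT_\omega[\Phi(b)](a-b)\dd b$. By \eqref{eq:mellin}, the identity \eqref{eq:push} becomes
\begin{equation}\label{eq:A}
\cA=\sum_{j<\ell}z_j\,\zeta*\Phi_j+\omega_\ell\star\Phi_\ell-\sum_{p\geq\ell}\omega_{p+1}\star\Theta_p.
\end{equation}
Proposition~\ref{prop:transport} and Minkowski's inequality give, for $u\geq0$ and scalar $\Theta$,
\begin{align}
\norm{\omega\star\Phi}_\cL&\ll\norm\omega_\rho\int\norm{\Phi(b)}\dd b,\label{eq:s0}\\
\norm{(1-S_{\alpha(a)+u})\,\omega\star\Theta}_\cL&\ll\norm\omega_\rho\int|\Theta(b)|\,e^{-c(u+\alpha(b))^+}\dd b,\label{eq:s1}\\
\norm{S_{\alpha(a)-u}\,\omega\star\Phi}_\cL&\ll\norm\omega_\rho\int\cN_{(\alpha(b)-u)^+}(\Phi(b))\dd b.\label{eq:s2}
\end{align}

\begin{lemma}\label{lem:sizes}
For $j\geq0$, $p\geq1$, $u\geq1$ and every integer $q\geq0$,
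\begin{gather}
\norm{\Phi_j(b)}\ll_qC_1^j(1+jR)^q\langle b\rangle^{-q},\qquad\cN_0(\Phi_j(b))\ll\eps^j,\label{eq:Phi}\\
\int\langle b\rangle^q|\Theta_p|\ll_q\eps^{p/3},\qquad\int|\Theta_0|\ll1,\qquad\int_{\alpha(b)<-u}|\Theta_0|\ll_qu^{-q}.\label{eq:Theta}
\end{gather}
\end{lemma}

\begin{proof}
The measure $(\mu-m)^{*j}$ is supported in $\{|\kappa|\leq CjR\}$. By \eqref{eq:V}, the derivatives of order $q$ of $t\mapsto V_t^j1$ therefore have norm at most $C_1^j(CjR)^q$. Integration by parts gives the first bound. The second is Proposition~\ref{prop:weak}.

In the same way, $|\Theta_p(b)|$ is both $\ll\eps^p$ and $\ll_qC_1^p(pR)^q\langle b\rangle^{-q}$. Taking the geometric mean gives the third bound, since $\eps=e^{-cR}$.

Finally, $\Theta_0$ is the convolution of the fixed Schwartz function $\Phi_0$ with the probability measure $H_*m$. The latter gives mass $\ll e^{-cu}$ to $\{\alpha<-u/2\}$, by Lemma~\ref{lem:tail} and $\alpha\kappa\geq0$. This proves the last two bounds.
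\end{proof}

\subsection{Localization in frequency}

We show that $\cA(a)$ oscillates at frequency about $e^{\alpha(a)}$, for every simple root $\alpha$.

\begin{lemma}\label{lem:loc}
We have $\norm\cA_\cL\ll\norm{\cG_n}_\rho$. Moreover, for $u\geq\sqrt R$,
\[
\norm{(1-S_{\alpha(a)+u})\cA}_\cL+\norm{S_{\alpha(a)-u}\cA}_\cL\ll u^{-r-1}\norm{\cG_n}_\rho.
\]
\end{lemma}

\begin{proof}
Take $\ell=0$ in \eqref{eq:A}. The functions $\Phi_0$ and $\Theta_p$ are scalar, so the bounds for $\cA$ and $(1-S_{\alpha(a)+u})\cA$ follow from \eqref{eq:s0}, \eqref{eq:s1} and Lemma~\ref{lem:sizes}.

To bound $S_{\alpha(a)-u}\cA$, we use \eqref{eq:A} with
\[
\ell=1\ \text{ if }u\leq R^2,\qquad\ell=\lceil\log u\rceil\ \text{ if }u>R^2.
\]
In both cases $\eps^{\ell/3}\ll u^{-r-1}$. The last sum in \eqref{eq:A} is thus acceptable, by \eqref{eq:s0} and \eqref{eq:Theta}.

Choose $c_2>0$ so that $|\alpha(b)|\leq u/2$ whenever $|b|\leq c_2u$. We have
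\begin{equation}\label{eq:far}
\int_{|b|>c_2u}\norm{\Phi_j(b)}\dd b\ll u^{-r-2}\qquad\text{if }j=0,\text{ or if }u>R^2\text{ and }j\leq\ell.
\end{equation}
For $j=0$ this is clear. In the other case, \eqref{eq:Phi} bounds the integral by a multiple of $u^{\log C_1}(\sqrt u\log u)^qu^{r-q}$, and we take $q$ large. Since $S_{\alpha(a)-u}=0$ unless $\alpha(a)\geq u$, the estimate \eqref{eq:far} deals with the first sum in \eqref{eq:A}.

By \eqref{eq:s2}, it remains to prove that
\begin{equation}\label{eq:goal}
\int\cN_{(\alpha(b)-u)^+}(\Phi_\ell(b))\dd b\ll u^{-r-1}.
\end{equation}
Suppose that $u>R^2$. The region $|b|>c_2u$ is handled by \eqref{eq:far}, because $\cN_y\ll\norm\cdot$. The region $|b|\leq c_2u$ contributes $\ll u^r\eps^\ell\leq u^{r-cR}$, by \eqref{eq:Phi}. This proves \eqref{eq:goal} in this case.

Suppose now that $\sqrt R\leq u\leq R^2$, so that $\ell=1$. For $b_1\in R\supp w$, define $\Psi_{b_1}$ by
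\[
\widehat\Psi_{b_1}(t)=\chi(t)\,\pi_t(m_{b_1}^\Gamma-m_{b_1})1.
\]
By \eqref{eq:mu}, $\Phi_1(b)$ is an average of the $\Psi_{b_1}(b)$, up to an error of norm $\ll e^{-cR}R^{r+1}\langle b\rangle^{-r-1}$. So it suffices to prove \eqref{eq:goal} for each $\Psi_{b_1}$.

Summing Lemma~\ref{lem:count} over unit balls gives $\sum_\gamma m_{b_1}(\gamma)e^{2\rho(\sigma_\gamma)}\langle\sigma_\gamma-b_1\rangle^q\ll_q1$ at every point of $B$. The same holds with an integral over $G$ in place of the sum, by Lemma~\ref{lem:tail}. Thus all derivatives of $e^{-it(b_1)}\widehat\Psi_{b_1}(t)$ are bounded, and $\norm{\Psi_{b_1}(b)}\ll_q\langle b-b_1\rangle^{-q}$. This handles the region $|b-b_1|>c_2u$.

In the remaining region, $y=(\alpha(b)-u)^+$ satisfies $\alpha(b_1)-y\gg\sqrt R$. Proposition~\ref{prop:shell} then gives $\cN_y(\Psi_{b_1}(b))\ll e^{-c\sqrt R}$. This region has volume $\ll R^{2r}$, and $R^{2r}e^{-c\sqrt R}\ll u^{-r-1}$.
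\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The argument is of Cotlar type. For $|t|\leq1/2$, we have $\widehat\cA(t)=\widehat\zeta(t)\sum_jz_jV_t^j1$, and
\[
\norm{\widehat\cA(t)}^2\leq\int I(b)\dd b,\qquad\text{where }\ I(b)=\int|\langle\cA(a),\cA(a+b)\rangle|\dd a.
\]
Clearly $I(b)=I(-b)\leq\norm\cA_\cL^2$. Let $|b|\geq C\sqrt R$. After changing the sign of $b$ if needed, some simple root satisfies $\alpha(b)=2u$ with $u\geq c|b|\geq\sqrt R$. The projection $S=S_{\alpha(a)+u}$ equals $S_{\alpha(a+b)-u}$, and
\[
|\langle\cA(a),\cA(a+b)\rangle|\leq\norm{\cA(a)}\,\norm{S\cA(a+b)}+\norm{(1-S)\cA(a)}\,\norm{\cA(a+b)}.
\]
Lemma~\ref{lem:loc} gives $I(b)\ll|b|^{-r-1}\norm{\cG_n}_\rho^2$. Hence $\int I\ll R^{r/2}\norm{\cG_n}_\rho^2$.
\end{proof}

\section{Transience and absolute continuity}\label{sec:boot}

In this section we bound $\cG_{n+1}$ in terms of the errors, and prove Theorem~\ref{thm:main}. For $|t|\leq1/2$, set $F(t)=\sum_{p\geq0}f_p(t)$.

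\subsection{A renewal equation}

\begin{lemma}\label{lem:renewal}
For $n\geq0$ and $|t|\leq1/2$,
\[
\norm{T_0^n1}\ll R^{r/4}\norm{\cG_n}_\rho,\qquad|1-F(t)|\,\norm{\pi_t(\cG_n)1}\ll R^{r/4}\norm{\cG_n}_\rho.
\]
\end{lemma}

\begin{proof}
Put $e_0=1$ and $e_i=\widehat m(t)\int_BT_t^{i-1}1$ for $i\geq1$. Then $|e_i|\leq1$, and $e_i=1$ if $t=0$. From $T_t^i=V_t^i+\sum_{j<i}V_t^j\pi_t(m)T_t^{i-1-j}$ we get
\[
T_t^i1=\sum_{j\leq i}e_{i-j}V_t^j1,\qquad e_{i+1}=\sum_{j\leq i}e_{i-j}f_j(t).
\]
The first claim now follows from Proposition~\ref{prop:key}.

Let $E_i=e_0+\dots+e_i$, with $E_i=0$ for $i<0$. Summing the two identities gives $\pi_t(\cG_n)1=\sum_{j\leq n}E_{n-j}V_t^j1$, and
\[
(1-F(t))E_i=1-\sum_{j\geq0}f_j(t)\,(E_i-E_{i-1-j}).
\]
The right-hand side is bounded by $1+\sum_j(j+1)\eps^j\ll1$. Apply Proposition~\ref{prop:key} with $z_j=c\,(1-F(t))E_{n-j}$.
\end{proof}

\subsection{The role of the rank}

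Let $m^+=R^{-r}e^{-2\rho\kappa}\one_{|\kappa|\leq C'R}$, where $C'$ exceeds the constant in \eqref{eq:m}. This density has bounded total mass, and $\mu(\gamma)\ll m^+(\gamma h)$ for $h$ near the identity. The next lemma is the only place where we need the rank to be large.

\begin{lemma}\label{lem:trans}
If $r\geq4$ and $R$ is large, then
\[
\int_{|t|\leq1/2}\frac{|\widehat{m^+}(t)|^2}{|1-F(t)|^2}\dd t\ll R^{-r}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:count}, the measures $H_*m$ and $H_*m^+$ have densities $\ll R^{-r}$. They are supported in a ball of radius $CR$. Plancherel's formula gives $\int|\widehat{m^+}|^2\ll R^{-r}$.

After rescaling by $R$, the probability measure $H_*m$ has bounded density and bounded support. Hence $1-\operatorname{Re}\widehat m(t)\gg\min(1,R^2|t|^2)$. Its mean $\bar b$ equals $Rb_0+O(1)$ by Lemma~\ref{lem:tail}, and $\operatorname{Im}\widehat m(t)=t(\bar b)+O(R^2|t|^2)$.

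Consider $F_1=F-\widehat m=\sum_{p\geq1}f_p$. Its $C^2$-norm on $\{|t|\leq1/2\}$ is $\ll\eps^{1/3}$, by \eqref{eq:Theta}. We have $F_1(-t)=\overline{F_1(t)}$. Also $F_1(0)=0$, because $\mu$ and $m$ have the same mass. So $\operatorname{Re}F_1(t)=O(\eps^{1/3}|t|^2)$, and
\[
\operatorname{Re}(1-F(t))\gg\min(1,R^2|t|^2),\qquad\operatorname{Im}F(t)=t(b_R)+O(R^2|t|^2),
\]
for some $b_R\in\fa$ with $|b_R|\gg R$.

For $|t|\geq1/R$ we thus have $|1-F|\gg1$, and this region contributes $\ll R^{-r}$. For $|t|\leq1/R$ we have $|1-F(t)|\gg R^2|t|^2+|t(b_R)|$. After rescaling and rotating, this region contributes at most a multiple of
\[
R^{-r}\int_{|t|\leq1}\frac{\dd t}{(|t|^2+|t_1|)^2}\ll R^{-r}\int_{t'\in\R^{r-1},\ |t'|\leq1}\frac{\dd t'}{|t'|^2}.
\]
The last integral is finite because $r-1\geq3$.
\end{proof}

\subsection{Closing the induction}

\begin{lemma}\label{lem:back}
For $n\geq0$,
\[
\norm{\cG_n*\mu}_\rho^2\ll\int_{|t|\leq1/2}|\widehat{m^+}(t)|^2\,\norm{\pi_t(\cG_n)1}^2\dd t.
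\]
\end{lemma}

\begin{proof}
Fix a nonnegative Schwartz function $\chi_0$ on $\fa$, positive on the closed ball of radius $2$, whose Fourier transform is supported in $\{|t|\leq1/2\}$. With $\sigma_g=\sigma(g,g^{-1}\xi)$, put
\[
\mathcal E(a,\xi)=\int_G(\cG_n*m^+)(g)\,e^{2\rho(\sigma_g)}\chi_0(a-\sigma_g)\dd g.
\]
Its Fourier transform in $a$ is $\widehat\chi_0(t)\,\widehat{m^+}(t)\,\pi_t(\cG_n)1$. So $\norm{\mathcal E}_\cL^2$ is bounded by a multiple of the right-hand side of the claim.

Restrict the integral to disjoint sets $\gamma O$, where $O$ is a small neighborhood of the identity. This gives
\[
\mathcal E(a,\xi)\gg\sum_\gamma(\cG_n*\mu)(\gamma)\,e^{2\rho(\sigma_\gamma)}\one_{|a-\sigma_\gamma|\leq1}.
\]
All terms are nonnegative. Squaring, keeping the diagonal and integrating, we get
\[
\norm{\mathcal E}_\cL^2\gg\sum_\gamma(\cG_n*\mu)(\gamma)^2\int_Be^{2\rho\sigma(\gamma,\cdot)}.
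\]
The last integral is $\gg e^{2\rho\kappa(\gamma)}$, by Lemma~\ref{lem:tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:renewal}, \ref{lem:trans} and \ref{lem:back} give $\norm{\cG_n*\mu}_\rho\ll R^{-r/4}\norm{\cG_n}_\rho$. Since $\cG_{n+1}=\delta_e+\cG_n*\mu$, we can fix $R$ so large that
\[
\norm{\cG_{n+1}}_\rho\leq1+\tfrac12\norm{\cG_n}_\rho\qquad(n\geq0).
\]
By induction, $\norm{\cG_n}_\rho\leq2$ for all $n$. By Lemma~\ref{lem:renewal}, the densities $T_0^n1$ of the measures $\mu^{*n}*\leb$ are bounded in $L^2(B)$. Any weak limit point $f$ of their Ces\`aro averages is the density of a $\mu$-stationary probability measure. Lattices are Zariski-dense, so this measure is $\nu$.

Finally, $f\geq\mu(\gamma)\pi(\gamma)f$ for every $\gamma$, and $\supp\mu$ is symmetric and generates $\Gamma$. So $\{f>0\}$ is $\Gamma$-invariant up to null sets. It has full measure, by Moore's ergodicity theorem.
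\end{proof}

\section{Singularity in real hyperbolic spaces}\label{sec:hyp}

We now prove Theorem~\ref{thm:hyp}, with fresh notation. Let $\Gamma<\Isom(\HH^n)$ be discrete and non-elementary, and let $\mu$ be a finitely supported generating measure on $\Gamma$. Put $d=n-1$. Choose $o\in\HH^n$ with trivial stabilizer, and set $L=\max_{\gamma\in\supp\mu}\operatorname{dist}(o,\gamma o)$.

The $\mu$-walk converges almost surely to the boundary, and its hitting measure $\nu$ is the unique stationary probability measure \cite[\S7]{Kai00}. The same holds for the reflected walk, with hitting measure $\check\nu$. We assume that $\nu$ is not singular, so that $\nu\ll\leb$, and seek a contradiction.

\subsection{The current of the walk}

We build a current from the two-sided walk; compare \cite{Kai94}. Let $\mathbb P_\gamma$ be the law of the path $(X_k)_{k\in\Z}$ with $X_0=\gamma$ and independent increments $X_{k-1}^{-1}X_k$ of law $\mu$. Its limit points $\xi$ at $-\infty$ and $\eta$ at $+\infty$ have joint law $\gamma\check\nu\otimes\gamma\nu$. They are almost surely distinct.

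The measure $\mathbf P=\sum_\gamma\mathbb P_\gamma$ is invariant under $\Gamma$ and under the time shift. The shift has a measurable fundamental domain: ask that $\operatorname{dist}(o,X_ko)$ first reach its minimum at $k=0$. Restrict $\mathbf P$ to such a domain, and let $J$ be its image under $(\xi,\eta)$. The measure $J$ does not depend on the domain, so it is $\Gamma$-invariant. It has the same null sets as $\sum_\gamma\gamma\check\nu\otimes\gamma\nu$.

\begin{lemma}\label{lem:J}
There is a finite measure $\vartheta$ with full support in $\partial\HH^n$ such that
\[
\dd J=|\xi-\eta|^{-2d}\dd\vartheta(\xi)\dd\!\leb(\eta),
\]
where $|\xi-\eta|$ is the chordal distance.
\end{lemma}

\begin{proof}
We first check that $J$ is locally finite off the diagonal. Let $I_k$ be the segment of the geodesic $(\xi,\eta)$ between the projections of $X_ko$ and $X_{k+1}o$. These segments have length at most $L$ and cover the geodesic. For a ball $O\subset\HH^n$, it follows that
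\[
\int\operatorname{length}\bigl((\xi,\eta)\cap O\bigr)\dd J\leq\int\operatorname{length}(I_0\cap O)\dd\mathbf P\leq L\cdot\#\{\gamma:\gamma O\cap O\neq\emptyset\}<\infty.
\]

Next we run a Hopf argument. Let $\vartheta_0$ be a convex combination of all the $\gamma\check\nu$, with positive weights. Then $J$ has a density $f$ with respect to $|\xi-\eta|^{-2d}\,\vartheta_0\otimes\leb$. Each $\gamma\in\Gamma$ multiplies this reference measure by a function of $\xi$ alone. So the ratio $f(\xi,\eta')/f(\xi,\eta)$ is $\Gamma$-invariant.

Given $x\in\HH^n$ and an integer $i\geq1$, use a half-space model with $\xi$ at infinity. Let $\Delta_i(\xi,\eta,x)$ be the average of $\min(1,|f(\xi,\eta')/f(\xi,\eta)-1|)$ as $\eta'$ ranges over the ball of $\R^d$ with center $\eta$ and radius $i$ times the height of $x$. This does not depend on the model, and is $\Gamma$-invariant.

Under $\mathbb P_e$, the sequence $\Delta_i(\xi,\eta,X_ko)$ is therefore stationary. As $k\to+\infty$, the height of $X_ko$ tends to $0$. So the sequence tends to $0$ almost surely, by Lebesgue's differentiation theorem. Hence $\Delta_i(\xi,\eta,o)=0$ almost surely, for every $i$. This means that $f(\xi,\cdot)$ is essentially constant for $\check\nu$-almost every $\xi$. By invariance, the same holds for $\vartheta_0$-almost every $\xi$.

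This gives the formula, with a nonzero measure $\vartheta$ which is finite because $J$ is locally finite. The second marginal of $J$ is then equivalent to $\leb$, and it is carried by the limit set of $\Gamma$. So the limit set is the whole sphere, and $\Gamma$ acts minimally on it. The support of $\vartheta$ is closed and invariant, hence full.
\end{proof}

\subsection{Crossing a hyperplane}

A co-oriented hyperplane $\Pi\subset\HH^n$ cuts the sphere into two open caps $\Omega^-$ and $\Omega^+$. Set
\[
A_\Pi=\{\gamma\in\Gamma:\operatorname{dist}(\gamma o,\Pi)\leq L\}.
\]
The next lemma adapts an argument of \cite{KT,Bog}.

\begin{lemma}\label{lem:inj}
Let $\varphi\in L^1(\Omega^+,\leb)$. Suppose that for every $\gamma\in A_\Pi$, the function $\varphi$ is $\gamma\nu$-integrable with integral zero. Then $\varphi=0$ almost everywhere.
\end{lemma}

\begin{proof}
A path from $\Omega^-$ to $\Omega^+$ visits $A_\Pi$, and has a first visit. As a fundamental domain for these paths, take those whose first visit occurs at time $0$. Past and future are independent under $\mathbb P_\gamma$, so
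\[
J_{|\Omega^-\times\Omega^+}=\sum_{\gamma\in A_\Pi}\vartheta_\gamma\otimes(\gamma\nu)_{|\Omega^+}
\]
for some positive measures $\vartheta_\gamma$ on $\Omega^-$. For compact $E\subset\Omega^-$, the function $\one_E(\xi)\varphi(\eta)$ is $J$-integrable by Lemma~\ref{lem:J}, and its integral is zero by the last formula. Since $\vartheta$ has full support, the continuous function $\xi\mapsto\int\varphi(\eta)|\xi-\eta|^{-2d}\dd\!\leb(\eta)$ vanishes on $\Omega^-$.

Project stereographically from a point of $\Omega^-$, so that $\Omega^+$ becomes a ball in $\R^d$. For $x$ outside its closure, $\int\varphi(y)|x-y|^{-2j}\dd y$ vanishes when $j=d$. The Laplacian of $|x|^{-2j}$ is $2j(2j+2-d)|x|^{-2j-2}$, so the integral vanishes for all integers $j\geq d$. By polynomial approximation, $\int\varphi(y)e^{-|x-y|^2}\dd y=0$ for these $x$. By analyticity, this holds for all $x$. Taking Fourier transforms gives $\varphi=0$.
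\end{proof}

\subsection{Averaging over all hyperplanes}

The space of co-oriented hyperplanes carries an $\Isom(\HH^n)$-invariant measure $\dd\Pi$. The hyperplanes meeting a given ball form a set of positive finite measure. Let $\mathsf m(\Pi,\gamma,\gamma')\geq0$ be measurable and invariant under the diagonal action of $\Gamma$. Then $\mathsf m(\Pi,e,\gamma)=\mathsf m(\gamma^{-1}\Pi,\gamma^{-1},e)$, which gives the mass transport identity
\begin{equation}\label{eq:MTP}
\int\sum_\gamma\mathsf m(\Pi,e,\gamma)\dd\Pi=\int\sum_\gamma\mathsf m(\Pi,\gamma,e)\dd\Pi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let $v_0<\infty$ be the measure of $\{\Pi:e\in A_\Pi\}$. Choose $\delta>0$ so that the ball $O=B(o,2\delta)$ has disjoint $\Gamma$-translates. The orthogonal projection $p_\Pi:\Omega^+\to\Pi$ is a diffeomorphism. Put $\Omega_{\Pi,\gamma}=p_\Pi^{-1}(\gamma O\cap\Pi)$. On the union of these disjoint sets, consider the measure
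\[
\lambda_\Pi=p_\Pi^*\mathrm{vol}_\Pi+\sum_{\gamma\in A_\Pi}\gamma\nu.
\]
It is equivalent to $\leb$ there, and dominates a positive multiple of it. Apply \eqref{eq:MTP} to $\one_{\gamma\in A_\Pi}\,\gamma\nu(\Omega_{\Pi,\gamma'})$. This gives
\[
\int\sum_{\gamma\in A_\Pi}\gamma\nu(\Omega_{\Pi,e})\dd\Pi\leq v_0.
\]
So for almost every $\Pi$, all the sets $\Omega_{\Pi,\gamma}$ have finite $\lambda_\Pi$-measure.

Define $Q_\Pi:L^2(\lambda_\Pi)\to\ell^2(A_\Pi)$ by $Q_\Pi\varphi(\gamma)=\int\varphi\dd(\gamma\nu)$. It is a contraction by Cauchy--Schwarz, and it is injective by Lemma~\ref{lem:inj}. Its polar part $W_\Pi$ is therefore an isometry. It is the strong limit of $Q_\Pi(Q_\Pi^*Q_\Pi+1/i)^{-1/2}$ as $i\to\infty$, so it depends measurably and $\Gamma$-equivariantly on $\Pi$.

Let $k\geq1$, and choose disjoint open shells $O_1,\dots,O_k$ centered at $o$, with radii between $\delta$ and $2\delta$. If $\Pi$ meets $B(\gamma o,\delta)$, let $\varphi_{\Pi,\gamma,j}$ be the indicator function of $p_\Pi^{-1}(\gamma O_j\cap\Pi)$, normalized in $L^2(\lambda_\Pi)$. Otherwise, let it be zero. For fixed $\Pi$, the nonzero functions among these are orthonormal. Set
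\[
\mathsf m(\Pi,\gamma,\gamma')=\one_{\gamma'\in A_\Pi}\sum_{j=1}^k\bigl|(W_\Pi\varphi_{\Pi,\gamma,j})(\gamma')\bigr|^2.
\]
Since $W_\Pi$ is an isometry, $\sum_\gamma\mathsf m(\Pi,e,\gamma)=k$ whenever $\Pi$ meets $B(o,\delta)$. By Bessel's inequality, $\sum_\gamma\mathsf m(\Pi,\gamma,e)\leq\one_{e\in A_\Pi}$.

Let $v_1>0$ be the measure of the set of hyperplanes meeting $B(o,\delta)$. Then \eqref{eq:MTP} gives $kv_1\leq v_0$. As $k$ is arbitrary, this is a contradiction.
\end{proof}

\end{document}
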